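\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Claim}[theorem]{Claim}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hT}{\widehat{T}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{Fourier decay for Gibbs measures of analytic iterated function systems}
\author{Claude}
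\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove polynomial Fourier decay for every Gibbs measure of a real analytic IFS on $\R^d$, provided that the IFS has no self-similar factor and its attractor lies in no analytic hypersurface. The maps need not be conformal, and arbitrary overlaps are allowed. For holomorphic IFSs on the plane we obtain decay outside three explicit classes, each containing counterexamples; attractors that lie on curves are included. We also obtain polynomial decay for all strongly irreducible non-compact self-affine measures. The proof combines an invariance principle for composition operators with a non-conformal flattening estimate.
\end{abstract}

\section{Introduction}
\subsection{Fourier decay for analytic iterated function systems}
For a Borel probability measure $\nu$ on $\R^d$ and $q\in\R^d$ write
$$\mathcal{F}_q(\nu):=\int e^{2\pi i\langle q,x\rangle}\,d\nu(x).$$
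We say that $\nu$ has \textit{polynomial Fourier decay} if $\mathcal{F}_q(\nu)=O(|q|^{-\alpha})$ for some $\alpha>0$. For dynamically defined measures one expects such decay unless the dynamics contains some self-similarity; see the survey \cite{Sa} for background and applications. Algom, Rodriguez Hertz and Wang \cite{ARW} confirmed this for the self-conformal measures of a holomorphic IFS on the disc, assuming that the IFS is not conjugate to a self-similar one and that its attractor lies on no analytic curve. Our purpose is to prove a theorem of this form in every dimension, for all Gibbs measures, and without conformality.

Let $D\subset\R^d$ be the closure of a bounded connected open set. A map is \textit{analytic} on $D$ if it is real analytic near $D$, and an \textit{analytic hypersurface} is the zero set of an analytic function that is not identically zero on $D$. An \textit{analytic IFS} is a finite family $\Phi=\{f_a\}_{a\in\cA}$ of analytic maps $f_a:D\to D$ whose Jacobian matrices $\nabla f_a(x)$ are invertible and have norm less than $1$ for all $x\in D$. For a word $w=w_1\dots w_n$ put $f_w=f_{w_1}\circ\dots\circ f_{w_n}$. The \textit{attractor} $K$ is the image of the coding map
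$$\cA^\N\ni\omega\mapsto x_\omega:=\lim_{n\to\infty}f_{\omega|_n}(x),$$
which does not depend on $x\in D$. A \textit{Gibbs measure} for $\Phi$ is the image $\nu$, under this map, of the shift invariant Gibbs measure $\PP$ of a H\"older potential on $\cA^\N$. Bernoulli measures $\PP$ give the stationary measures $\nu=\sum_a p_a\cdot f_a\nu$, where all $p_a>0$.

A \textit{self-similar factor} of $\Phi$ is a finite collection of non-constant analytic maps $h_1,\dots,h_s:D\to\R^{d'}$ such that
\begin{equation}\label{Eq factor}
h_i\circ f_a=S_{a,i}\circ h_{\pi_a(i)}\qquad\text{for all }a\in\cA,\ 1\le i\le s,
\end{equation}
where the $\pi_a$ are permutations and the $S_{a,i}$ are similarities of $\R^{d'}$. For $s=1$ this is a semi-conjugacy to a self-similar IFS. The permutations account for systems such as affine maps that interchange the coordinate axes. Here is our main result.

\begin{theorem}\label{Main Theorem}
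Let $\Phi$ be an analytic IFS on $D\subset\R^d$, $d\geq1$. Assume:
\begin{enumerate}
\item $\Phi$ has no self-similar factor; and
\item $K$ is not contained in an analytic hypersurface.
\end{enumerate}
Then every Gibbs measure $\nu$ has polynomial Fourier decay. So does the push-forward $F\nu$, for every analytic map $F:D\to\R^{k}$ whose image lies in no affine hyperplane.
\end{theorem}

We make some comments on the statement.
\begin{enumerate}
\item Neither assumption can be omitted, as is shown by the middle-thirds Cantor measure and by a non-linear IFS that preserves a hyperplane. Analyticity also matters: there is a $C^\infty$ IFS on the line, not $C^1$ conjugate to a self-similar one, with a stationary measure whose Fourier transform does not tend to $0$ \cite{ABRS}.

\item The assumptions can be checked by hand. On $D=[0,1]^2$ take
$$f_1(x,y)=\left(\tfrac x2,\tfrac y3\right),\qquad f_2(x,y)=\tfrac13\left(1+x+\tfrac{y^2}4,\ 1+y+\tfrac{x^2}4\right).$$
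The numbers $2^{-j}3^{-l}$ are distinct. So, along the points $f_1^n(\frac13,\frac13)\in K$, a non-zero analytic function is asymptotic to a single term of its Taylor series at $0$. This gives (2). If \eqref{Eq factor} holds then $h_i\circ f_1^{s!}$ is a similarity composed with $h_i$. Comparing norms of Taylor coefficients, each $h_i$ has exactly one non-constant term. But then $h_i\circ f_2$ has at least two, contradicting \eqref{Eq factor}. This gives (1).

\item The proof uses compactness and does not give a numerical value for the exponent.
\end{enumerate}

For holomorphic IFSs on the plane we can also treat the cases where (1) or (2) fails.

\begin{theorem}\label{Theorem plane}
Let $\Omega\subset\C$ be a bounded domain, and let $f_a:\Omega\to\Omega$, $a\in\cA$, be injective holomorphic maps whose images are relatively compact in $\Omega$. Then every Gibbs measure has polynomial Fourier decay, unless one of the following holds:
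\begin{enumerate}
\item[(a)] All the maps $f_a$ are affine.
\item[(b)] Some cylinder $f_w(K)$ is contained in a line.
\item[(c)] There is an injective holomorphic $h:\Omega\to\C$ such that $h\circ f_a=r_ah+t_a$ with $r_a,t_a\in\R$ for all $a$, and $h$ agrees on some cylinder $f_w(K)$ with a real affine function $\R^2\to\R$.
\end{enumerate}
\end{theorem}

Each of the three classes contains measures with no decay. This is clear for (a) and (b). For (c), conjugate the middle-thirds IFS on $\{|z|<2\}$ by $z\mapsto z+iz^2/10$. The result satisfies neither (a) nor (b), and its uniform measure projects to the Cantor measure on the real axis. This is the partial linearity obstruction of \cite{BY}. The argument also applies to affine maps.

\begin{theorem}\label{Theorem affine}
Let $f_a(x)=A_ax+t_a$, $a\in\cA$, be invertible affine contractions of $\R^d$. Suppose that $K$ lies in no affine hyperplane, and that no probability measure on the projective space of $\R^d$ is invariant under all the transposes $A_a^{T}$. Then every Gibbs measure has polynomial Fourier decay.
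\end{theorem}

By Furstenberg's lemma \cite{Fu}, the hypotheses hold if $K$ is not a point and the group generated by the $A_a$ is strongly irreducible and not relatively compact in $\mathrm{PGL}_d(\R)$.

We now compare these results with earlier work. On the line, polynomial decay holds for the non-atomic stationary measures of any analytic IFS containing a non-affine map. This combines results of Algom, Rodriguez Hertz and Wang \cite{ARW1}, Baker and Sahlsten \cite{BS}, Algom, Chang, Wu and Wu \cite{ACWW}, and Baker and Banaji \cite{BB}. On the plane, Banaji and Yu \cite{BY} complemented \cite{ARW} by treating IFSs that are conjugate to self-similar. Together, the two papers cover the stationary measures of non-affine holomorphic IFSs on a disc whose attractor lies on no analytic curve. Since (b) and (c) force $K$ into such a curve, Theorem \ref{Theorem plane} contains this result. It extends it to Gibbs measures, general domains, and attractors on curves, three directions raised in \cite{ARW}. Schottky groups and hyperbolic Julia sets were treated earlier in \cite{LNP} and \cite{Le}.

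In arbitrary dimension, Baker, Khalil and Sahlsten \cite{BKS} proved polynomial decay for affinely non-concentrated Gibbs measures of conformal IFSs, under strong separation and a non-integrability condition. They also treated non-conformal systems of carpet type. They assume less smoothness than we do, so their theorems are not contained in ours. Leclerc and Ren \cite{LR} proved polynomial decay for SRB measures of analytic skew products. We are not aware of an earlier result for general non-linear non-conformal IFSs, even with separation. For self-affine measures, Li and Sahlsten \cite{LS} proved decay to $0$ when the linear group is proximal and strongly irreducible. They obtained a polynomial rate when its Zariski closure is also connected and $\R$-split, and in dimensions $2$ and $3$. Theorem \ref{Theorem affine} requires neither proximality nor these conditions on the Zariski closure.

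\subsection{Fourier decay via an invariance principle}
The general scheme goes back to Kaufman \cite{Ka} and Bourgain and Dyatlov \cite{BD}, and was developed systematically in \cite{BKS}. One writes the Fourier transform as an average over many frequencies, shows that few frequencies are bad (flattening), and shows that those in the average are spread out (non-concentration). Without conformality there is in general no scale at which the maps can be linearized. So our frequencies are the functions $\phi\circ f_w$ themselves, where $\phi$ is the phase, and both steps need new proofs.

Non-concentration is proved in Section \ref{Section NC}. It takes the place of the spectral gap and the renewal theorem of \cite{ARW}. Suppose that $\phi\circ f_w$ is almost the same function for a large set of words $w$, and cut such a word in two. The direction of the phase at the cut is determined by the prefix. It is also determined by the suffix, since we know where the phase ends up. As in the invariance principle of Furstenberg \cite{Fu} and Ledrappier \cite{Led}, this yields an essentially invariant measure on the space of directions. Here that space is infinite dimensional, and we show that such a measure produces a self-similar factor.

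Flattening is proved in Section \ref{Section flat}. Khalil's theorem \cite{Kh} requires non-concentration near hyperplanes inside round balls, which can fail for non-conformal measures; see \cite{AK} for a related difficulty on curves. We use instead a cancellation argument in the spirit of Dolgopyat \cite{Do} and Dyatlov and Jin \cite{DJ}, and count bad frequencies with respect to norms that change along the orbit. The three theorems are deduced in Section \ref{Section decay}.

\section{Non-concentration}\label{Section NC}
\subsection{Setting and notation}\label{Section setting}
We work with complex extensions. Let $U\subset\C^d$ be a bounded connected open set. Let $f_a:U\to U$, $a\in\cA$, be holomorphic maps with everywhere invertible derivative, whose images lie in a compact set $U'\subset U$. Let $\cB$ be the Banach space of bounded holomorphic functions on $U$ modulo constants, with the norm $\|\phi\|=\diam\phi(U)$. Put
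$$T_w\phi=\phi\circ f_w,\qquad \hT_w\phi=T_w\phi/\|T_w\phi\|\quad(\phi\neq0).$$
Thus $T_{wv}=T_vT_w$. Each $T_a$ is injective since $f_a$ is open, and compact by Montel's theorem. Also,
$$\rho:=\max_a\|T_a\|<1.$$
Otherwise Montel's theorem gives $\phi$ with $\diam\phi(U')=\diam\phi(U)=1$, which is impossible as $\phi(U')$ is compact and $\phi(U)$ is open. Applying this to the coordinates gives $\diam f_w(U)=O(\rho^{|w|})$. So $x_\omega$, $K$ and $\nu$ are defined as before. We fix $\omega_0\in\cA^\N$ and put $x_0=x_{\omega_0}$. Until the end of Section \ref{Section osc} we assume:
\begin{enumerate}
\item[(A1)] $K\subset\R^d$.
\item[(A2)] A holomorphic function on $U$ that vanishes on $K$ is identically zero.
\end{enumerate}

Let $\cH\subset\cB$ be the closed real subspace of functions that are real on $K$; we always use such representatives. It is invariant under every $T_a$, and $\cH\cap i\cH=\{0\}$ by (A2). It contains the space $V_k$ of real polynomials of degree at most $k$, modulo constants.

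The Taylor coefficients of $\phi\in\cH$ at $x\in K$ are real. Indeed, $\phi(z)-\overline{\phi(\bar z)}$ is holomorphic on a ball around $x$ and vanishes at the points of $K$ in it. The ball contains some $f_w(U)$, so the function is zero by (A2). Let $\Pi_u\phi\in V_k$ be the Taylor polynomial of $\phi$ at $f_u(x_0)$. By Cauchy's estimates,
\begin{equation}\label{Eq Taylor}
\|T_u(\phi-\Pi_u\phi)\|\le C_k\,\rho^{k|u|}\|\phi\|.
\end{equation}

Write $J^k_x\phi=(\partial^\alpha\phi(x))_{1\le|\alpha|\le k}$ for the jet of $\phi\in\cB$ at $x\in K$. By the chain rule, $J_x^kT_a\phi$ is the image of $J^k_{f_a(x)}\phi$ under an invertible linear map that depends continuously on $x$. So there is $R=R_k\ge1$ such that
\begin{equation}\label{Eq jets}
|J^k_x\phi|\le R\|\phi\|,\qquad R^{-1}|J^k_{f_a(x)}\phi|\le|J^k_xT_a\phi|\le R|J^k_{f_a(x)}\phi|.
\end{equation}

Finally, let $\sigma$ be the shift, and let $\PP_w$ be the law of $\sigma^{|w|}\omega$ given that $\omega$ lies in the cylinder $[w]$. We use the following standard property of Gibbs measures \cite[Chapters 2 and 3]{PP}. There are $b\ge1$ and $\rho_0<1$ such that the densities $G_w=d\PP_w/d\PP$ satisfy
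\begin{equation}\label{Eq Gibbs}
b^{-1}\le G_w\le b,\qquad |G_w(\omega)-G_w(\omega')|\le b\rho_0^{\,j}\quad\text{if }\omega|_j=\omega'|_j.
\end{equation}
In particular $b^{-1}\le\PP[uv]/(\PP[u]\PP[v])\le b$, and the support of $\nu$ is $K$.

\subsection{Preliminaries}
For $M>0$ let $\cS_M$ be the closure of
$$\{\hT_a\phi:\ a\in\cA,\ 0\ne\phi\in\cB,\ \|T_a\phi\|\ge e^{-M}\|\phi\|\}.$$
Since the $T_a$ are compact, $\cS_M$ is a compact subset of the unit sphere of $\cB$. The following Lemma is our substitute for bounded distortion.

\begin{Lemma}\label{Lemma tight}
For every compact $\cK\subset\cB\setminus\{0\}$ there is $\Lambda>0$ such that for all $\phi\in\cK$ and $n\ge1$:
\begin{enumerate}
\item $\|T_w\phi\|\ge e^{-\Lambda n}\max(1,\|\phi\|)$ whenever $|w|\le n$.
\item For all $\omega$ and $M$, there are at most $\Lambda n/M$ indices $1\le j\le n$ with $\hT_{\omega|_j}\phi\notin\cS_M$.
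\end{enumerate}
\end{Lemma}
\begin{proof}
The open sets $\{(\phi,x):J_x^k\phi\neq0\}$ increase with $k$ and cover $\cK\times K$. So $|J_x^k\phi|\ge c$ on $\cK\times K$ for some $k$ and $c>0$. By \eqref{Eq jets}, $\|T_w\phi\|\ge cR^{-|w|-1}$, which gives (1). The ratios $\|T_{\omega|_j}\phi\|/\|T_{\omega|_{j-1}}\phi\|$ are at most $1$, and their product over $j\le n$ is at least $e^{-\Lambda n}$. So at most $\Lambda n/M$ of them are smaller than $e^{-M}$.
\end{proof}

Next is a \L ojasiewicz type inequality. For self-similar measures, compare \cite{BY}.

\begin{Lemma}\label{Lemma Loj}
For every compact $\cK\subset\cB\setminus\{0\}$ there are $C,c>0$ such that for all large $n$, every function $\phi$ representing an element of $\cK$, and all $t\in\C$,
$$\PP\left\{\omega:\ \dist\big(t,\phi(f_{\omega|_n}(K))\big)\le e^{-Cn}\right\}\le e^{-cn}.$$
Consequently, the zero set of a non-zero holomorphic function on $U$ is $\nu$-null.
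\end{Lemma}
\begin{proof}
Take $\Lambda$ from Lemma \ref{Lemma tight} and $M=2\Lambda$. By (A2) and compactness, there is $\delta>0$ with $\diam\zeta(K)\ge4\delta$ for all $\zeta\in\cS_M$. Fix $L$ with $\rho^L\le\delta$. Call a word $v$ good if $|v|\le n-L$ and $\hT_v\phi\in\cS_M$. For good $v$ there is $x\in K$ with $|\phi(f_v(x))-t|\ge2\delta\|T_v\phi\|$. Choose $u=u(v)\in\cA^L$ with $x\in f_u(K)$. Then
$$|\phi-t|\ge\delta\|T_v\phi\|\ge\delta e^{-\Lambda n}\quad\text{on }f_{vu}(K).$$
So, if $C=\Lambda+1$ and $n$ is large, on our event no good prefix $v$ of $\omega$ is followed by $u(v)$.

Every $\omega$ has at least $n/2-L$ good prefixes. Selecting them greedily gives $\lfloor n/2L\rfloor-1$ stopping times that are at least $L$ apart. At each of them, $u(v)$ follows with conditional probability at least $b^{-1}\min_{u\in\cA^L}\PP[u]$. This proves the estimate. For the last assertion, let $g$ be non-constant and holomorphic on $U$. Apply the estimate to the bounded functions $g\circ f_a$, and use $\nu\le b\sum_af_a\nu$.
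\end{proof}

We also need the following form of the Azuma--Hoeffding inequality. Let $(\mathcal{G}_j)$ be a filtration, and consider at most $n$ random variables $X_j\in[0,1]$, where $X_j$ is $\mathcal{G}_{j+L}$-measurable. Treating each residue class modulo $L$ separately, we get
\begin{equation}\label{Eq Azuma}
\PP\Big\{\Big|\sum_j\big(X_j-\E(X_j|\mathcal{G}_j)\big)\Big|\ge\epsilon n\Big\}\le2L\,e^{-\epsilon^2n/2L^2}.
\end{equation}

\subsection{Statement of non-concentration and reduction to an invariance principle}
\begin{Definition}\label{Def NC}
A compact set $\cK\subset\cH$ is \emph{non-concentrated} if there are $C_0,c_0>0$ such that for all large $n$, all $\phi\in\cK$ and all $\psi\in\cH$,
$$\PP\{\omega:\ \|T_{\omega|_n}\phi-\psi\|\le e^{-C_0n}\}\le e^{-c_0n}.$$
A \emph{conformal family} is a non-empty finite collection $\cV$ of subspaces of $\cH$, of the same finite positive dimension and each with an inner product, such that every $T_a$ permutes $\cV$ and every map $T_a:V\to T_aV$, $V\in\cV$, is a similarity.
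\end{Definition}

Choosing an orthonormal basis in each member of a conformal family gives maps $h_i$ that satisfy \eqref{Eq factor} on $U$.

\begin{theorem}\label{Theorem NC}
If there is no conformal family, then every compact $\cK\subset\cH\setminus\{0\}$ is non-concentrated.
\end{theorem}

Let $\Sigma$ be the unit sphere of $\cH$; the maps $\hT_u:\Sigma\to\Sigma$ are continuous. Theorem \ref{Theorem NC} follows at once from the next two Lemmas.

\begin{Lemma}\label{Lemma inv}
If a compact set $\cK\subset\cH\setminus\{0\}$ fails to be non-concentrated, then there is a probability measure $\mu$ on $\Sigma$, carried by a countable union of compact sets, such that
\begin{equation}\label{Eq inv}
b^{-2}\mu\le\hT_u\mu\le b^2\mu\qquad\text{for every word }u.
\end{equation}
\end{Lemma}

\begin{Lemma}\label{Lemma Furst}
If such a measure $\mu$ exists, then there is a conformal family.
\end{Lemma}

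\subsection{Proof of Lemma \ref{Lemma inv}}
For every $t\in\N$ there are $n=n_t\ge t$, $\phi_t\in\cK$ and $\psi_t\in\cH$ such that the event
$$E_t=\{\omega:\ \|T_{\omega|_n}\phi_t-\psi_t\|\le e^{-tn}\}$$
has probability at least $e^{-n/t}$. Let $\E_t$ denote expectation conditioned on $E_t$. Put $Y_j=\hT_{\omega|_j}\phi_t$, and define $\mu_t$ by
$$\int F\,d\mu_t=\frac1n\sum_{j=1}^n\E_tF(Y_j).$$
By Lemma \ref{Lemma tight}, $\mu_t(\cS_M)\ge1-\Lambda/M$ for all $M$ and $t$. By Prokhorov's theorem we may pass to a subsequence along which $\mu_t$ converges weakly to a probability measure $\mu$ carried by $\Sigma\cap\bigcup_M\cS_M$.

Fix a word $u$ of length $L\geq 1$ and a $1$-Lipschitz function $F:\Sigma\to[0,1]$. Let $\xi_j$ be the indicator of the event $\omega_{j+1}\dots\omega_{j+L}=u$. We evaluate
$$Z_t:=\frac1{n\,\PP[u]}\sum_{j=1}^{n-L}\E_t\big(\xi_jF(Y_{j+L})\big)$$
in two ways. Note that for fixed $\epsilon$ and $L$, the event in \eqref{Eq Azuma} has conditional probability $o(1)$ given $E_t$, as $t\to\infty$.

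\medskip
\noindent\textbf{Reading the word forwards.} We have $\xi_jF(Y_{j+L})=\xi_jF(\hT_uY_j)$, and $Y_j$ is a function of $\omega|_j$. The $\PP$-expectation of $\xi_j$ given $\omega|_j$ lies between $b^{-1}\PP[u]$ and $b\,\PP[u]$. So by \eqref{Eq Azuma},
\begin{equation}\label{Eq forward}
b^{-1}\int F\circ\hT_u\,d\mu\le\liminf Z_t\le\limsup Z_t\le b\int F\circ\hT_u\,d\mu.
\end{equation}

\medskip
\noindent\textbf{Reading the word backwards.} Fix $M,\eta>0$. We claim that for large $t$ and every $1\le i\le n$ the following holds: if $\omega,\omega'\in E_t$ agree in the positions $i+1,\dots,n$, and $Y_i(\omega),Y_i(\omega')\in\cS_M$, then $\|Y_i(\omega)-Y_i(\omega')\|<\eta$.

Suppose not. Put $y=T_{\omega|_i}\phi_t$ and $y'=T_{\omega'|_i}\phi_t$, where we may assume $\|y\|\ge\|y'\|$. Then $(y-y')/\|y\|$ belongs to
$$\{\zeta-s\zeta':\ \zeta,\zeta'\in\cS_M,\ \|\zeta-\zeta'\|\ge\eta,\ 0\le s\le1\}.$$
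This set is compact and does not contain $0$. Let $\Lambda'$ be its constant from Lemma \ref{Lemma tight}. With $v=\omega_{i+1}\dots\omega_n$ we obtain
$$2e^{-tn}\ge\|T_v(y-y')\|\ge e^{-\Lambda'n}\|y\|\ge e^{-(\Lambda+\Lambda')n}.$$
This is false for large $t$, and the claim follows.

By the claim there are functions $F_i\in[0,1]$, depending only on $\omega_{i+1},\dots,\omega_n$, such that $|F(Y_i)-F_i|\le\eta$ whenever $\omega\in E_t$ and $Y_i\in\cS_M$. Hence
$$\frac1n\sum_{i=1}^n\E_t|F(Y_i)-F_i|\le\eta+\Lambda/M.$$
By \eqref{Eq Gibbs} and shift invariance, the $\PP$-expectation of $\xi_j$ given $\omega_{j+L+1},\dots,\omega_n$ also lies between $b^{-1}\PP[u]$ and $b\,\PP[u]$. Apply \eqref{Eq Azuma} to the variables $\xi_jF_{j+L}$, revealing the letters in the order $\omega_n,\omega_{n-1},\dots$. Letting $t\to\infty$, and then $\eta\to0$ and $M\to\infty$, we get
\begin{equation}\label{Eq backward}
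b^{-1}\int F\,d\mu\le\liminf Z_t\le\limsup Z_t\le b\int F\,d\mu.
\end{equation}
As $F$ was arbitrary, \eqref{Eq forward} and \eqref{Eq backward} give \eqref{Eq inv}. \hfill$\Box$

\subsection{Proof of Lemma \ref{Lemma Furst}}
For a subspace $V$ write $\mu(V)=\mu(V\cap\Sigma)$. We first show that some finite dimensional subspace has positive measure. Choose a compact $\cK\subset\Sigma$ with $\mu(\cK)\ge1/2$. Take $\Lambda$ from Lemma \ref{Lemma tight}, fix $k$ with $\rho^ke^\Lambda<1$, and put $r=\dim V_k$. Let $|u|=n$. By \eqref{Eq Taylor}, the set $\hT_u\cK$ lies within distance $\delta_n=C_k(\rho^ke^\Lambda)^n$ of the $r$-dimensional space $T_uV_k$. So the continuous function
$$\Delta(\zeta_0,\dots,\zeta_r)=\min\Big\{\Big\|\sum t_i\zeta_i\Big\|:\ t_i\in\R,\ \sum|t_i|=1\Big\}$$
is at most $\delta_n$ on $(\hT_u\cK)^{r+1}$. By \eqref{Eq inv}, $\mu(\hT_u\cK)\ge1/(2b^2)$. Letting $n\to\infty$, we see that $\mu^{r+1}\{\Delta=0\}>0$. By Fubini's theorem this would be impossible if all finite dimensional subspaces were null.

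The rest follows Furstenberg's argument \cite{Fu}. Let $V$ have the least dimension among subspaces of positive measure, and let $\cV$ be the set of all the subspaces $T_uV$. By \eqref{Eq inv} each has measure at least $b^{-2}\mu(V)$, and by minimality distinct ones meet in a null set. So $\cV$ is finite. Since $T_a$ is injective, it permutes $\cV$.

We claim that the condition numbers of the maps $T_u|_{V'}$, $V'\in\cV$, are bounded. If not, there are $V',V''\in\cV$ and words $u_n$ such that the maps $T_{u_n}:V'\to V''$, scaled to have norm $1$, converge to a non-invertible map $A\neq0$. By minimality, $\mu(\ker A)=\mu(AV')=0$. For $\zeta\in V'\setminus\ker A$, the points $\hT_{u_n}\zeta$ converge to a point of $AV'$. So every open neighbourhood $O$ of $AV'\cap\Sigma$ satisfies
$$b^2\mu(O)\ge\liminf_n\,(\hT_{u_n}\mu)(O)\ge\mu(V').$$
Shrinking $O$ gives $\mu(AV')>0$, a contradiction.

Fix a Lebesgue measure on each member of $\cV$, and let $X$ be their external direct sum. Let $\widetilde T_u$ act on each summand $V'$ by the positive multiple of $T_u:V'\to T_uV'$ that preserves volume. These operators form a semigroup, which by the claim is relatively compact in $\mathrm{GL}(X)$. Its closure is a compact subsemigroup of a group, hence a compact group, and so it preserves an inner product on $X$. Restricting this inner product to the summands makes $\cV$ a conformal family. \hfill$\Box$

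\subsection{The linearizable case}
The following complement to Theorem \ref{Theorem NC} is needed only for Theorem \ref{Theorem plane}. The mechanism is the one used for non-linear images of self-similar measures in \cite{Ka, ACWW, BB, BY}.

\begin{Proposition}\label{Prop linear}
Let $h:U\to\C^d$ have coordinates in $\cH$ and everywhere invertible derivative. Suppose that $h\circ f_a=A_ah+t_a$, where the $A_a$ are commuting invertible real matrices. Let $W\subset\cH$ be the real span of the coordinates of $h$. Then every compact $\cK\subset\cH\setminus W$ is non-concentrated.
\end{Proposition}
\begin{proof}
For $\phi\in\cH$ consider the row vector $g_\phi=\nabla\phi\,(\nabla h)^{-1}$. If $g_\phi$ is constant then $\phi\in(W+iW)\cap\cH=W$. So for $\phi\in\cK$ and $a\in\cA$, the element $g_\phi\circ f_a$ of $\cB^d$ is non-zero, and it depends continuously on $\phi$. Its coordinate of largest norm therefore lies in a fixed compact subset of $\cB\setminus\{0\}$.

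By the chain rule, $g_{T_w\phi}(x_0)=g_\phi(f_w(x_0))A_w$. So, if $|w|=n$ and $\|T_w\phi-\psi\|\le e^{-C_0n}$, then
$$\left|g_\phi(f_w(x_0))-g_\psi(x_0)A_w^{-1}\right|\le e^{-(C_0-C_1)n},$$
where $C_1$ depends only on $h$ and the IFS. The matrix $A_w$ takes at most $(n+1)^{|\cA|}$ values. For each value and each first letter $a$, apply Lemma \ref{Lemma Loj} to the largest coordinate of $g_\phi\circ f_a$ and the word $w_2\dots w_n$. If $C_0$ is large, the sum of the resulting probabilities is exponentially small.
\end{proof}

\section{Flattening without conformality}\label{Section flat}
In this Section we show that the oscillatory integral is small for most phases in any family that is spread out in a finite dimensional space.

\begin{theorem}\label{Theorem flat}
Let $V\subset\cH$ be finite dimensional and let $\beta,c>0$. There is $\tau>0$ such that the following holds for all large $m$. For each $u\in\cA^m$ let $\theta_u$ be a finitely supported probability measure on $\{P\in V:\|T_uP\|\le e^{\beta m}\}$, and suppose that
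\begin{equation}\label{Eq spread}
\theta_u\{P:\ \|T_{uv}(P-Q)\|\le1\}\le e^{-cm}\qquad\text{for all }Q\in V\text{ and }|v|\le m.
\end{equation}
Then
\begin{equation}\label{Eq flat}
\sum_{u\in\cA^m}\PP[u]\int\Big|\int e^{iT_uP(x_\omega)}\,d\PP_u(\omega)\Big|^2d\theta_u(P)\le e^{-\tau m}.
\end{equation}
\end{theorem}

\subsection{A cancellation Lemma}
Given $0<\kappa<1$, call $g:\cA^\N\to\C$ a \textit{test function} if $|g|\le1$, and $|g(\omega)-g(\omega')|\le\kappa\rho^j$ whenever $j\geq0$ and $\omega|_j=\omega'|_j$. For a word $v$ and $\psi\in\cH$ put
$$I_v(\psi)=\sup_g\Big|\int e^{i\psi(x_\omega)}g(\omega)\,d\PP_v(\omega)\Big|\le1,$$
the supremum being over test functions. If $g$ is a test function then so is $\omega\mapsto g(u\omega)$. Splitting the integral into cylinders and using the Cauchy--Schwarz inequality, we get for every $L\ge1$
\begin{equation}\label{Eq sub}
I_v(\psi)^2\le\sum_{u\in\cA^L}\PP_v[u]\,I_{vu}(T_u\psi)^2.
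\end{equation}
Given $\gamma$ and $L$, we say that $\psi$ \textit{cancels at} $v$ if \eqref{Eq sub} remains true after its right hand side is multiplied by $1-\gamma$.

\begin{Lemma}\label{Lemma cancel}
Let $\cC=-\cC$ be a compact subset of $\cH$ whose elements have norm at most $1$ and are non-constant on $K$. There are $\kappa,\gamma\in(0,1)$ and $L\ge1$ such that, for every word $v$ and all $\psi,\psi'\in\cH$ with $\psi'-\psi\in\cC$, at least one of $\psi,\psi'$ cancels at $v$.
\end{Lemma}
\begin{proof}
For $\zeta\in\cC$ we have, by \eqref{Eq Gibbs},
$$1-\Big|\int e^{i\zeta(x_\omega)}d\PP_v\Big|^2\ge b^{-2}\iint\big(1-\cos(\zeta(x)-\zeta(y))\big)\,d\nu(x)\,d\nu(y)>0.$$
By compactness there is $\gamma>0$ such that $|\int e^{i\zeta(x_\omega)}d\PP_v|\le1-9\gamma$ for all $\zeta\in\cC$ and all $v$. Put $\kappa=\gamma/3$ and choose $L$ with $\rho^L\le\kappa^2$.

Let $s^2$ and $(s')^2$ be the right hand sides of \eqref{Eq sub} for $\psi$ and $\psi'$. By symmetry we may assume $0\le s\le s'$. Write $\psi'=\psi+\zeta$, and for $u\in\cA^L$ put
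$$p_u=\PP_v[u],\qquad c_u=\int e^{i\psi(f_u(x_\omega))}d\PP_{vu}(\omega),\qquad z_u=e^{i\zeta(f_u(x_0))}.$$
Then $\sum p_u|c_u|^2\le s^2$, and $|\sum p_uz_u|\le1-9\gamma+\rho^L\le1-8\gamma$.

Let $g$ be a test function, and let $G(\omega)$ be either $g(\omega)$ or $g(\omega)e^{i\zeta(x_\omega)}$. In both cases $G$ varies by at most $2\rho^j$ on cylinders of length $j$. So $\omega\mapsto G(u\omega)-G(u\omega_0)$ is $2\kappa$ times a test function, and
$$\Big|\int e^{i\psi(x_\omega)}G\,d\PP_v-\sum p_uG(u\omega_0)c_u\Big|\le2\kappa\sum p_uI_{vu}(T_u\psi)\le2\kappa s.$$
Since also $|g(u\omega_0)-g(\omega_0)|\le\kappa$, the two choices of $G$ give
$$I_v(\psi)\le\Big|\sum p_uc_u\Big|+\gamma s,\qquad I_v(\psi')\le\Big|\sum p_uz_uc_u\Big|+\gamma s.$$
For a suitable $z\in\C$ of modulus $1$,
$$\Big|\sum p_uc_u\Big|+\Big|\sum p_uz_uc_u\Big|=\Big|\sum p_u(1+zz_u)c_u\Big|\le s\Big(2+2\Big|\sum p_uz_u\Big|\Big)^{1/2}\le(2-4\gamma)s.$$
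Hence $I_v(\psi)+I_v(\psi')\le(2-2\gamma)s\le(1-\gamma)(s+s')$. So $I_v(\psi)\le(1-\gamma)s$ or $I_v(\psi')\le(1-\gamma)s'$.
\end{proof}

\subsection{Regular times}
Let $r=\dim V$. The norms $\|T_{\omega|_j}P\|$ may drop abruptly as $j$ grows. We therefore count with the seminorms
$$|P|_{\omega,j}:=\left|J^r_{x_{\sigma^j\omega}}T_{\omega|_j}P\right|,\qquad P\in V,$$
which by \eqref{Eq jets} change by a factor of at most $R=R_r$ at each step. Given $M,\Gamma\ge1$, call $j$ a \textit{regular time} for $\omega$ if for all $0\ne P\in V$,
\begin{equation}\label{Eq regular}
\hT_{\omega|_j}P\in\cS_M\qquad\text{and}\qquad\|T_{\omega|_j}P\|\le\Gamma|P|_{\omega,j}.
\end{equation}

\begin{Lemma}\label{Lemma regular}
For every $\epsilon>0$ there are $M,\Gamma\geq 1$ and $c_1>0$ such that for all large $N$, with probability at least $1-e^{-c_1N}$, all but at most $\epsilon N$ of the times $1\le j\le N$ are regular.
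\end{Lemma}
\begin{proof}
The convex bodies $B_j=\{P\in V:\|T_{\omega|_j}P\|\le1\}$ increase with $j$. Lemma \ref{Lemma tight}, applied to the unit sphere of $V$, gives $B_N\subset e^{\Lambda N}B_0$. Suppose the first condition in \eqref{Eq regular} fails at time $j$. Then some $P$ has $\|T_{\omega|_{j-1}}P\|=1$ and $\|T_{\omega|_j}P\|<e^{-M}$. The sets $lP+\frac12B_{j-1}$, for integers $0\le l\le e^M/2$, lie in $B_j$ and have disjoint interiors. So $\vol B_j\ge2^{-r-1}e^M\vol B_{j-1}$. For large $M$, this happens at most $\epsilon N/3$ times, for every $\omega$. Fix such an $M$.

Let $\mathcal{E}$ be the compact set of tuples $\boldsymbol\zeta\in(\cS_M\cap\cH)^r$ such that $\|\sum t_i\zeta_i\|\ge\max|t_i|$ for all real $t_i$. If the first condition holds at time $j$, then an Auerbach basis of $T_{\omega|_j}V$ belongs to $\mathcal{E}$. Define a continuous function on $\mathcal{E}\times K$ by
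$$\Theta(\boldsymbol\zeta,x)=\min\{|J^r_x\zeta|:\ \zeta\in\mathrm{span}_\R\,\boldsymbol\zeta,\ \|\zeta\|=1\}.$$
Since $\cH\cap i\cH=\{0\}$, the functions $\zeta_0=1,\zeta_1,\dots,\zeta_r$ are linearly independent over $\C$. The classical Wronskian criterion (see \cite{BoD}) then provides multi-indices $\alpha_0,\dots,\alpha_r$, with $|\alpha_i|\le i$, such that $\det(\partial^{\alpha_i}\zeta_l)_{0\le i,l\le r}$ is not identically zero. Where this determinant is non-zero, $\Theta(\boldsymbol\zeta,x)>0$. By Lemma \ref{Lemma Loj}, this is so for $\nu$-almost every $x$.

Thus the upper semicontinuous functions $\boldsymbol\zeta\mapsto\nu\{x:\Theta(\boldsymbol\zeta,x)\le2/\Gamma\}$ decrease to $0$ as $\Gamma\to\infty$. By Dini's theorem, for some $\Gamma$ this function is at most $\epsilon/(3b)$ on all of $\mathcal{E}$. Choose $L_1$ so that every $\Theta(\boldsymbol\zeta,\cdot)$ varies by at most $1/\Gamma$ on each $f_u(K)$ with $|u|=L_1$.

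Let $X_j$ be the indicator of the following event: the first condition holds at time $j$, and for a basis $\boldsymbol\zeta\in\mathcal{E}$ of $T_{\omega|_j}V$ we have $\Theta(\boldsymbol\zeta,\cdot)\le1/\Gamma$ somewhere on $f_{\omega_{j+1}\dots\omega_{j+L_1}}(K)$. Then $X_j$ depends only on $\omega|_{j+L_1}$, and its expectation given $\omega|_j$ is at most $\epsilon/3$. By \eqref{Eq Azuma}, $\sum_{j\le N}X_j\le2\epsilon N/3$ outside an exponentially small event. Finally, if the first condition holds and $X_j=0$, then $j$ is regular.
\end{proof}

\subsection{Proof of Theorem \ref{Theorem flat}}
\noindent\textbf{Choice of parameters.} Fix an integer $l\ge3$ with $e^\beta\rho^{l-1}<1$. Put $N=lm$ and $Z=(1+2R)^r$. Fix $0<\epsilon<1/l$ so small that for all large $m$,
\begin{equation}\label{Eq epsilon}
Z^{2\epsilon N}\sum_{i\le\epsilon N}\binom Ni\le e^{cm/2}.
\end{equation}
Take $M,\Gamma,c_1$ from Lemma \ref{Lemma regular} and put $\delta=1/(\Gamma R)$. By (A2), Lemma \ref{Lemma cancel} applies to
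$$\cC=\{t\zeta:\ \zeta\in\cS_M\cap\cH,\ \delta/R\le t\le1\},$$
and it provides $\kappa,\gamma,L$. None of the constants $\epsilon,M,\Gamma,c_1,\kappa,\gamma,L$ depends on $m$.

\medskip
\noindent\textbf{Iterating the cancellation.} For $P\in V$ let $\cD(P,\omega)$ be the set of $m\le j<N$ such that $T_{\omega|_j}P$ cancels at $\omega|_j$. We claim that for every word $v$ of length $j\ge m$,
$$I_v(T_vP)^2\le\E\Big((1-\gamma)^{|\cD(P,\omega)\cap[j,\infty)|/L}\ \Big|\ [v]\Big).$$
This is trivial for $j\ge N$, and we proceed by downward induction. If $T_vP$ does not cancel at $v$, apply \eqref{Eq sub} with words of length one. If it does, move $L$ steps forward. This gains a factor $1-\gamma$ and skips at most $L$ elements of $\cD(P,\omega)$. The claim follows.

Since $1$ is a test function, the left hand side of \eqref{Eq flat} is at most
\begin{equation}\label{Eq after}
\iint(1-\gamma)^{|\cD(P,\omega)|/L}\,d\theta_{\omega|_m}(P)\,d\PP(\omega).
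\end{equation}

\medskip
\noindent\textbf{Counting phases that rarely cancel.} Fix $\omega$ with at most $\epsilon N$ irregular times in $[1,N]$, and write $|\cdot|_j=|\cdot|_{\omega,j}$. Since $\epsilon N<m$, there is a regular time $j_0\in[m,2m]$. Then $|\cdot|_{j_0}$ is a norm on $V$, and by \eqref{Eq jets} so is every $|\cdot|_j$.

Fix a set $\cD$ of at most $\epsilon N$ integers in $[m,N)$. Let $E$ be the set of $P$ in the support of $\theta_{\omega|_m}$ with $\cD(P,\omega)=\cD$. Let $n_j$ be the largest size of a subset of $E$ whose points are at distance at least $\delta$ from one another in $|\cdot|_j$. For $m\le j<N$ we have:
\begin{enumerate}
\item $n_j\le Zn_{j+1}$. Indeed, $E$ is covered by $n_{j+1}$ balls of $|\cdot|_{j+1}$-radius $\delta$. Each lies in a ball of $|\cdot|_j$-radius $R\delta$, which contains at most $Z$ points that are $\delta$-separated, by a volume comparison.

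\item If $j$ is regular and $j\notin\cD$, then $n_j\le n_{j+1}$. Indeed, suppose $P,P'\in E$ satisfy $\delta\le|P-P'|_j\le R\delta$. By \eqref{Eq jets} and \eqref{Eq regular}, $T_{\omega|_j}(P-P')\in\cC$. Lemma \ref{Lemma cancel} then gives $j\in\cD$, a contradiction. So a $\delta$-separated subset of $E$ for $|\cdot|_j$ is in fact $R\delta$-separated, and hence $\delta$-separated for $|\cdot|_{j+1}$.
\end{enumerate}
Also $n_N\le1$ for large $m$, since $|P|_N\le R\rho^{N-m}e^{\beta m}<\delta/2$ on $E$. Therefore $n_{j_0}\le Z^{2\epsilon N}$.

So $E$ is covered by $Z^{2\epsilon N}$ balls of $|\cdot|_{j_0}$-radius $\delta$. By \eqref{Eq regular} and \eqref{Eq spread}, each has $\theta_{\omega|_m}$-measure at most $e^{-cm}$. Summing over $\cD$ and using \eqref{Eq epsilon},
$$\theta_{\omega|_m}\{P:\ |\cD(P,\omega)|\le\epsilon N\}\le e^{-cm/2}.$$
Hence \eqref{Eq after} is at most $e^{-c_1N}+e^{-cm/2}+(1-\gamma)^{\epsilon N/L}$, which decays exponentially in $m$. \hfill$\Box$

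\section{Proofs of the main Theorems}\label{Section decay}
\subsection{From non-concentration to decay}\label{Section osc}
\begin{theorem}\label{Theorem osc}
Let $\cK\subset\cH$ be compact and non-concentrated. There are $C,\alpha>0$ such that for all $\phi\in\cK$, all $\lambda\ge1$ and every word $\eta$ (possibly empty),
$$\Big|\int e^{i\lambda\phi(x_\omega)}\,d\PP_\eta(\omega)\Big|\le C\lambda^{-\alpha}.$$
\end{theorem}
\begin{proof}
\textbf{Choice of parameters.} Let $C_0,c_0$ be as in Definition \ref{Def NC}. Put $p=b^{-1}\min_a\PP[a]$, so that $\PP_w[u]\ge p^{|u|}$ for all $w,u$. Choose an integer $\ell$, then $\beta$, and then an integer $k$, such that
$$e^{-c_0\ell}p^{-2}\le e^{-2},\qquad\beta=C_0(\ell+2)+1,\qquad e^\beta\rho^k\le e^{-1}.$$
Let $m$ be the largest integer with $2e^{C_0(\ell+2)m}\le\lambda$. We may assume that $\lambda$ is large, so that $(1+C_k)\lambda\|\phi\|\le e^{\beta m}$ on $\cK$.

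\medskip
\noindent\textbf{Polynomial approximation.} For $w\in\cA^{\ell m}$ and $u\in\cA^m$ put $P_{w,u}=\lambda\Pi_uT_w\phi\in V_k$. By \eqref{Eq Taylor},
\begin{equation}\label{Eq approx}
\|\lambda T_{wu}\phi-T_uP_{w,u}\|\le e^{-m},\qquad\|T_uP_{w,u}\|\le e^{\beta m}.
\end{equation}
Let $\theta_u$ be the law of $P_{w,u}$ when $w$ is chosen with probability $\PP_\eta[w]$. The integral we want to bound equals
$$\sum_{w,u}\PP_\eta[w]\,\PP[u]\int e^{i\lambda\phi(f_{wu}(x_\omega))}\,G_{\eta w}(u\omega)\,d\PP_u(\omega).$$
By \eqref{Eq Gibbs} and \eqref{Eq approx}, its modulus is at most
\begin{equation}\label{Eq terms}
b\sum_u\PP[u]\int\Big|\int e^{iT_uP(x_\omega)}d\PP_u(\omega)\Big|\,d\theta_u(P)+b\rho_0^m+be^{-m}.
\end{equation}

\medskip
\noindent\textbf{Non-concentration.} Let $Q\in V_k$ and $|v|\le m$. Let $E$ be the set of $w\in\cA^{\ell m}$ with $\|T_{uv}(P_{w,u}-Q)\|\le1$. For $w\in E$, \eqref{Eq approx} gives
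$$\|T_{wuv}\phi-\lambda^{-1}T_{uv}Q\|\le2/\lambda\le e^{-C_0|wuv|}.$$
So $\sum_{w\in E}\PP[wuv]\le e^{-c_0\ell m}$. Since $\PP[wuv]\ge b^{-1}p^{2m}\PP_\eta[w]$, we get $\sum_{w\in E}\PP_\eta[w]\le be^{-2m}\le e^{-m}$. This is \eqref{Eq spread} with $c=1$.

\medskip
\noindent\textbf{Conclusion of proof.} By Theorem \ref{Theorem flat} and the Cauchy--Schwarz inequality, \eqref{Eq terms} is at most $b(e^{-\tau m/2}+\rho_0^m+e^{-m})$. Since $m$ is comparable to $\log\lambda$, the Theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{Main Theorem}}
Let $U$ be the $\epsilon$-neighbourhood of $D$ in $\C^d$. For small $\epsilon$, the maps $F$ and $f_a$ extend to bounded holomorphic maps on $U$, and $\nabla f_a$ is invertible with norm at most some $\rho_1<1$ there. Then $f_a(U)$ lies in the $\rho_1\epsilon$-neighbourhood of $D$, so we are in the setting of Section \ref{Section setting}. Condition (A1) is clear. If a holomorphic function on $U$ vanishes on $K$, then by assumption (2) its real and imaginary parts vanish on $D$. This gives (A2). For the same reason, the elements of $\cH$ are real on $D$.

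A conformal family would thus give a self-similar factor, so there is none. The set $\cK=\{\langle\xi,F\rangle:\xi\in\R^k,\ |\xi|=1\}$ is compact in $\cH$. It does not contain $0$, because $F(D)$ lies in no hyperplane. By Theorems \ref{Theorem NC} and \ref{Theorem osc}, applied with $\lambda=2\pi|q|$ and the empty word $\eta$, the measure $F\nu$ has polynomial Fourier decay. Taking $F$ to be the identity gives the assertion about $\nu$. \hfill$\Box$

\subsection{Proof of Theorem \ref{Theorem plane}}
We assume that (b) fails, so $K$ is infinite. Fix one of the maps, say $f_1$, and let $p\in K$ be its fixed point. By the theorems of Koenigs and Hurwitz,
$$h=\lim_{n\to\infty}f_1'(p)^{-n}(f_1^n-p)$$
is an injective holomorphic function on $\Omega$. It is bounded, because $h=f_1'(p)^{-1}\,h\circ f_1$.

\begin{Claim}\label{Claim Koenigs}
Let $h_1,\dots,h_s:\Omega\to\R^{d'}$ be real analytic maps satisfying \eqref{Eq factor}, and let $Q$ be the product of the Hilbert--Schmidt norms of the $\nabla h_i$. If $Q$ does not vanish identically on $K$, then $h\circ f_a=r_ah+t_a$ for all $a$, with $r_a,t_a\in\C$.
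\end{Claim}
\begin{proof}
Since $f_a$ is conformal, \eqref{Eq factor} gives $(Q\circ f_a)\,|f_a'|^s=c_aQ$ with constants $c_a>0$. If $Q(z)=0$, then $Q$ vanishes at all the points $f_w(z)$, and hence on $K$. So $Q>0$ on $\Omega$. Taking $a=1$, we find $c_1=|f_1'(p)|^s$, and by iterating, $|h'|^s=Q/Q(p)$. Thus the holomorphic function $(h\circ f_a)'/h'$ has constant modulus, so it is constant.
\end{proof}

In the coordinates $(z,z')=(x+iy,x-iy)$ on $\C^2$, let $U=\{(z,z'):z\in\Omega,\ \overline{z'}\in\Omega\}$. Then $U\cap\R^2=\Omega$. A holomorphic map $f$ on $\Omega$, viewed as a map into $\R^2$, extends to $U$ as $(z,z')\mapsto\big(f(z),\overline{f(\overline{z'})}\big)$. So the extended IFS meets all the conditions of Section \ref{Section setting}, except possibly (A2).

\medskip
\noindent\textbf{Case 1: (A2) holds.} By Theorem \ref{Theorem osc}, it suffices to show that the set $\cK$ of unit linear functionals on $\R^2$ is non-concentrated. If there is no conformal family, this is Theorem \ref{Theorem NC}. Suppose there is one. The elements of $\cH$ have real Taylor series at points of $K$, so they are real on $\Omega$, and we obtain maps $h_i$ as in Claim \ref{Claim Koenigs}. The function $Q^2$ extends to a non-zero holomorphic function on $U$, so by (A2) the Claim applies.

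Multiplications by the numbers $r_a$ commute. So Proposition \ref{Prop linear} applies to the extension of $(\Re h,\Im h)$, and we are done unless $\cK$ meets $W$. In that case $\Re(cz-c'h(z))$ is constant on $\Omega$ for some $c\neq0$ and $c'\in\C$. Then $h$ is affine, and (a) holds.

\medskip
\noindent\textbf{Case 2: (A2) fails.} Then some non-zero real analytic function $g:\Omega\to\R$ vanishes on $K$. Consider a partial derivative of $g$ of least order that does not vanish identically on $K$. A derivative of order one less then vanishes on $K$ and has non-zero gradient at some point of $K$. Near this point $K$ lies on a regular analytic arc, which a local conformal map sends into $\R$. Composing this map with a suitable $f_w$, we obtain a bounded injective holomorphic function $\chi:\Omega\to\C$ with $\chi(K)\subset\R$.

Since $K$ is infinite, the conjugated IFS on $\chi(\Omega)$ meets all the conditions of Section \ref{Section setting} with $d=1$. We use $\chi$ to identify the corresponding space $\cH$ with the bounded holomorphic functions on $\Omega$ that are real on $K$, modulo constants.

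The function $S(z)=\overline{\chi^{-1}(\overline{\chi(z)})}$ is bounded and holomorphic on a neighbourhood of $K$, and $S(z)=\bar z$ on $K$. Fix $n$ such that this neighbourhood contains $f_w(\Omega)$ for all $w\in\cA^n$. The functions
$$\phi_{\xi,w}=\tfrac12\left(\bar\xi f_w+\xi\,S\circ f_w\right),\qquad|\xi|=1,\ w\in\cA^n,$$
agree on $K$ with $\langle\xi,f_w(\cdot)\rangle$. They form a compact set $\cK\subset\cH$, and $0\notin\cK$ because (b) fails. We have
$$\mathcal{F}_{\lambda\xi}(\nu)=\sum_{w\in\cA^n}\PP[w]\int e^{2\pi i\lambda\phi_{\xi,w}(x_\omega)}\,d\PP_w(\omega).$$
So by Theorem \ref{Theorem osc} it suffices to show that $\cK$ is non-concentrated, and by Theorem \ref{Theorem NC} we may assume that there is a conformal family. It gives non-constant holomorphic maps $h_i:\Omega\to\C^{d'}=\R^{2d'}$ satisfying \eqref{Eq factor}. The zeros of $Q$ are isolated, so Claim \ref{Claim Koenigs} applies.

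The number $f_1'(p)$ is real, being the limit of $(\chi(f_1(z))-\chi(p))/(\chi(z)-\chi(p))$ as $z\to p$ in $K\setminus\{p\}$. Therefore
$$\chi'(p)h=\lim_{j\to\infty}f_1'(p)^{-j}\big(\chi\circ f_1^j-\chi(p)\big)$$
is real on $K$. After replacing $h$ by this multiple, we have $h\in\cH$ and $r_a,t_a\in\R$. By Proposition \ref{Prop linear}, we are done unless some $\phi_{\xi,w}$ is a non-zero real multiple of $h$, up to a constant. Since $h\circ f_w$ is a real affine function of $h$, it then follows that $h$ is a real affine function of $\langle\xi,\cdot\rangle$ on $f_w(K)$. This is (c). \hfill$\Box$

\subsection{Proof of Theorem \ref{Theorem affine}}
Let $U\subset\C^d$ be a large ball centred at $0$. The conditions of Section \ref{Section setting} hold, except possibly (A2). The space $V_1$ of real linear functionals is invariant, and $T_a$ acts on it as $A_a^T$. We run the proofs of Theorems \ref{Theorem NC}, \ref{Theorem flat} and \ref{Theorem osc} with $\cH$ and every $V_k$ replaced by $V_1$. Condition (A2) entered these proofs in three places.
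\begin{enumerate}
\item It ensured that $\Pi_u$ maps $\cH$ into $V_k$. Now $\Pi_u$ is the identity.
\item It was used in Lemma \ref{Lemma regular}. Now every time $j\ge1$ is regular if $M$ and $\Gamma$ are large. Indeed, each $T_a$ is invertible on $V_1$, and $|J_x^r\phi|$ is a norm on $V_1$ that does not depend on $x$.
\item It ensured that the elements of $\cC$ are non-constant on $K$. This now holds because $K$ lies in no affine hyperplane.
\end{enumerate}
Finally, there is no conformal family $\cV$ in $V_1$. Otherwise, the average over $V\in\cV$ of the rotation invariant probability measures on the projective spaces of the $V$ would be invariant under all the $A_a^T$. So the unit sphere of $V_1$ is non-concentrated, and Theorem \ref{Theorem osc} gives polynomial Fourier decay. \hfill$\Box$

\end{document}
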